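\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sh}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\Hc}{\mathcal H}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\title{The region of uniqueness for the planar Radon transform\\ with arbitrary limited data}
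\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Radon transform in the plane when an arbitrary open set of lines is missing from the data. We find exactly the points at which the remaining data determine a compactly supported function. The missing lines form a subset of $\C^2$, and the undetermined points are the image of its polynomial hull under an explicit map to the plane. Outside this image the function is also determined by the attenuated Radon transform, for every smooth attenuation. We apply the result to two standard problems. In the interior problem, the undetermined region is the union of the ellipses that lie between the field of view and the support. If the lines through several small metal objects are discarded, the undetermined region shrinks to the segments joining the objects, and the cells enclosed by these segments are determined. The proofs use pencils of self-adjoint operators and their stability under perturbation.
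\end{abstract}

\section{Introduction}

In this article, we determine where an object can be recovered from incomplete tomographic data in the plane. We make no assumption on the shape of the data set. The result covers the classical Radon transform, and its uniqueness part extends to the attenuated transform of emission tomography.

We identify $\R^2$ with $\C$ and write $x\cdot\om=\Re(x\bar\om)$. For $(\om,s)\in\Xi:=S^1\times\R$, let
\[
L(\om,s)=\{x: x\cdot\om=s\},\qquad Rf(\om,s)=\int_{L(\om,s)}f(x)\,dx .
\]
Let $U\subset\Xi$ be the set of missing lines. We assume only that $U$ is open and \emph{symmetric}, that is, invariant under $(\om,s)\mapsto(-\om,-s)$. A \emph{ghost} for $U$ is a distribution $f\in\mathcal E'(\R^2)$ with $\supp Rf\subset U$. Two objects that differ by a ghost have the same data. We call a point \emph{undetermined} if it belongs to the support of some ghost, and \emph{determined} otherwise. If the object is known to be supported in an open convex set $D$, the lines that miss $D$ count as measured. Our problem is to describe the undetermined points in terms of $U$.

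Microlocal analysis answers the corresponding question for singularities. Quinto \cite{Q} identified the singularities that are visible in limited data. Frikel and Quinto \cite{FQ} described the visible singularities and the added artifacts for general weights and filters, and Borg et al.\ \cite{BFJQ} treated arbitrary data sets in the plane. These results do not say whether the values of $f$ are determined. With limited angle data, for instance, most singularities can be invisible and there is still no ghost.

For the values of $f$, many sufficient conditions are known. They include the support theorem \cite{He}, its local versions \cite{St,BQ}, and the region of interest methods of \cite{NDCK,NCP,DNCK}, which are surveyed in \cite{CD}. Clackdoyle et al.\ \cite{CGDMO} point out that the relation between the missing part of the sinogram and the largest recoverable region is not completely understood, even in two dimensions. The closest earlier work is that of H\"agg \cite{Ha} on the interior problem. He proves that a nonzero ghost exists if and only if an ellipse fits between the field of view and the support. His theorem concerns this one geometry, and it does not locate the points that are determined when ghosts exist.

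We solve the uniqueness problem pointwise and for every $U$. Send the line $L(\om,s)$ to the point $(\om^2,2s\om)\in\C^2$. Let $\widehat U$ be the union of the polynomial hulls of the images of the compact subsets of $U$. Our main result (Theorem \ref{thm:main}) is
\begin{equation}\label{eq:intro}
\{\text{undetermined points}\}=\Big\{\frac{w-z\bar w}{1-|z|^2}\;:\;(z,w)\in\widehat U,\ |z|<1\Big\}.
\end{equation}
Outside this set, $f$ is also determined by its attenuated Radon transform, whatever the smooth attenuation (Theorem \ref{thm:att}). We then evaluate \eqref{eq:intro} exactly for the interior problem (Theorem \ref{thm:interior}) and asymptotically for data with metal traces removed (Theorem \ref{thm:metal}). In the second case there are determined regions that are completely surrounded by undetermined points. No argument that propagates vanishing inward from the exterior can reach such a region.

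We take from H\"agg \cite{Ha} the coordinates on the space of lines and the Hardy space model that attaches an operator pencil to a ghost. Pencils in turn produce ghosts through the Weyl calculus \cite{An,SW}. The new steps are the two that localize this correspondence. Proposition \ref{prop:weyl} finds points in the support of the Weyl distribution of an arbitrary bounded operator. For matrices, this support was described in \cite{BY,JS} by means of an algebraic curve, which is not available here. Proposition \ref{prop:detour} shows that the contour in the inversion formula can be moved off the spectrum of the pencil. Its idea comes from the theory of strong stability of Krein, Gel'fand and Lidskii \cite{YS}.

Section \ref{sec:notation} fixes the notation, and Section \ref{sec:pencils} presents the results on pencils. The characterization is stated in Section \ref{sec:main} and extended to the attenuated transform in Section \ref{sec:att}. Section \ref{sec:appl} contains the two applications. All proofs are collected in the appendix.

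\section{Notation}\label{sec:notation}

We write $\om^\perp=i\om$ and let $B(x,r)$ be the open disc. The support function of a convex set $D$ is $h_D$. For compact $E\subset\Xi$, put
\[
E_\eps=\{(\om,s+t):(\om,s)\in E,\ |t|\le\eps\}.
\]
The Hilbert transform $Hg(s)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{g(t)}{s-t}\,dt$ always acts in the variable $s$.

Define
\[
\iota(\om,s)=(\om^2,2s\om),\qquad \Lambda=\iota(\Xi)=\{(z,w):|z|=1,\ \bar w=\bar zw\}.
\]
Thus $\Lambda$ is the space of unoriented lines. For $x\in\C$, let
\[
\ell_x(z)=x+z\bar x .
\]
Then $x\in L(\om,s)$ if and only if $\ell_x(\om^2)=2s\om$. So the graph of $\ell_x$ over $|z|\le1$ is a holomorphic disc whose boundary consists of the lines through $x$. For $|z|<1$, the equation $\ell_x(z)=w$ has the unique solution $x=(w-z\bar w)/(1-|z|^2)$.

Let $\mathcal P$ be the algebra of holomorphic polynomials in $(z,w)$. The polynomial hull of a compact set $X\subset\C^2$ is
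\[
\widehat X=\{\zeta\in\C^2:|p(\zeta)|\le\max_X|p|\ \text{ for all }p\in\mathcal P\}.
\]
A point $\zeta$ lies in $\widehat X$ if and only if there is a probability measure $m$ on $X$ with $\int p\,dm=p(\zeta)$ for all $p\in\mathcal P$ \cite{Ga}.

\begin{definition}
The \emph{shadow} $\Sh(U)$ is the set of $x\in\R^2$ such that $(z,\ell_x(z))\in\widehat{\iota(E)}$ for some $|z|<1$ and some compact $E\subset U$.
\end{definition}

The shadow is the right-hand side of \eqref{eq:intro}.

All operators are bounded and act on nonzero complex Hilbert spaces. Inner products are linear in the first variable. To an operator $T$ we attach
\[
A_\om=\Re(\bar\om T),\qquad \Sigma(T)=\{(\om,s):s\in\spec A_\om\},\qquad \ell_T(z)=T+zT^*.
\]
The self-adjoint family $A_\om$ is the \emph{pencil} of $T$. The set $\Sigma(T)$ is compact and symmetric, and
\begin{equation}\label{eq:perturb}
\Sigma(T+K)\subset\Sigma(T)_\eps\qquad\text{if }\|K\|\le\eps .
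\end{equation}
We will often use the identity
\begin{equation}\label{eq:polar}
\frac{\bar\om\,\ell_T(r\om^2)}{1+r}=\Re(\bar\om T)+i\tau\Im(\bar\om T),\qquad\tau=\frac{1-r}{1+r},\quad 0\le r\le1 .
\end{equation}
In particular, $\ell_T(\om^2)=2\om A_\om$ is a normal operator.

\section{Operator pencils}\label{sec:pencils}

This section presents the four statements on which the characterization rests. The first two refine \cite[Lemma 7]{Ha}. The first expresses the hull through spectra.

\begin{proposition}\label{prop:hull}
Let $E\subset\Xi$ be compact and symmetric, and let $|z_0|<1$. Then $(z_0,w_0)\in\widehat{\iota(E)}$ if and only if there is an operator $T$ with $\Sigma(T)\subset E$ and $w_0\in\spec\ell_T(z_0)$.
\end{proposition}

Consequently,
\begin{equation}\label{eq:shadow}
x\in\Sh(U)\iff
\begin{array}{l}
\ell_{T-x}(z)\text{ is not invertible for some }|z|<1\\
\text{and some }T\text{ with }\Sigma(T)\subset U.
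\end{array}
\end{equation}
The spectrum of an operator lies in the closure of its numerical range, and $\ip{\ell_T(z)v}{v}=\ell_{\ip{Tv}{v}}(z)$. Hence, in \eqref{eq:shadow}, the point $x$ lies in the closure of the numerical range of $T$.

The second statement will be applied to the sinogram of a ghost.

\begin{proposition}\label{prop:model}
Let $\nu\ne0$ be a complex measure with compact support in $\Lambda$ such that $\int zp\,d\nu=0$ for all $p\in\mathcal P$. Then there is an operator $T$ with $\iota(\Sigma(T))=\supp\nu$ and with the following property. If $q\in\mathcal P$ and $q(z,\ell_T(z))$ is invertible for all $|z|\le1$, then $q$ has no zeros on $\supp\nu$, and
\[
\int\frac{z\,\psi(z)}{q(z,w)}\,d\nu=0
\]
for every $\psi$ that is holomorphic in $|z|<1$ and continuous in $|z|\le1$.
\end{proposition}

Next, write $T=A_1+iA_2$ with $A_1,A_2$ self-adjoint. The \emph{Weyl distribution} $\W_T$ is the operator-valued distribution on $\R^2$ with Fourier transform $e^{-i(\xi_1A_1+\xi_2A_2)}$. It has compact support \cite{An}. By the Fourier slice theorem, the Radon transform of a matrix element $\ip{\W_Tu}{v}$ in the direction $\om$ is the spectral measure of $A_\om$ for the vectors $u,v$. So this matrix element is a ghost whenever $\Sigma(T)\subset U$.

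\begin{proposition}\label{prop:weyl}
If $\ell_{T-x}(z)$ is not invertible for some $|z|<1$, then $x\in\supp\W_T$.
\end{proposition}

Finally, suppose that $x_0\notin\Sh(U)$. Then the open disc $w=\ell_{x_0}(z)$, $|z|<1$, avoids the spectra in \eqref{eq:shadow}. Its boundary usually does not, because some lines through $x_0$ are missing. The next result moves the closed disc off the spectrum.

\begin{proposition}\label{prop:detour}
Let $\Sigma(T)_\eps\subset U$ and $x_0\notin\Sh(U)$. Then there are a polynomial $k(z)$ and a number $\delta_0>0$ such that
\begin{enumerate}[(i)]
\item the imaginary part of $\beta(\om):=k(\om^2)/(2\om)$ has only finitely many zeros on $S^1$;
\item $\ell_{T-x}(z)+\delta k(z)$ is invertible for $|z|\le1$, $|x-x_0|\le\eps/24$ and $0<\delta\le\delta_0$.
\end{enumerate}
\end{proposition}

\section{Characterization of the region of uniqueness}\label{sec:main}

\begin{theorem}\label{thm:main}
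Let $U\subset\Xi$ be open and symmetric.
\begin{enumerate}[(a)]
\item If $f\in\mathcal E'(\R^2)$ and $\supp Rf\subset U$, then $\supp f\subset\Sh(U)$.
\item For each $x\in\Sh(U)$ there is a real $f\in C_c^\infty(\R^2)$ with $\supp Rf\subset U$ and $f(x)\ne0$.
\end{enumerate}
Hence the set of undetermined points is exactly $\Sh(U)$.
\end{theorem}

The theorem shows that the undetermined set is open. It also shows that this set is the same for smooth objects as for distributions.

\begin{remark}
Each alternative has a witness that does not refer to the Radon transform. A point $x$ is undetermined if and only if, for some $|z_0|<1$, a probability measure with compact support in $\iota(U)$ satisfies the linear equations
\[
\int z^jw^n\,dm=z_0^j\,\ell_x(z_0)^n,\qquad j,n\ge0 .
\]
It is determined if and only if, for each $|z_0|<1$ and each compact $E\subset U$, some polynomial is larger in modulus at $(z_0,\ell_x(z_0))$ than on $\iota(E)$.
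\end{remark}

\begin{example}
The two classical uniqueness theorems can be read off from \eqref{eq:shadow}. If $U$ contains no line of some direction, then no $T$ satisfies $\Sigma(T)\subset U$, because spectra are nonempty. Thus $\Sh(U)=\emptyset$, which is uniqueness for limited angle data. If $U$ consists of the lines that meet an open convex set $D$, then $\Sigma(T)\subset U$ forces the closed numerical range of $T$ into $D$. The scalars $T=x\in D$ are admissible. Thus $\Sh(U)=D$, which is the support theorem.
\end{example}

\section{Generalization to the attenuated transform}\label{sec:att}

\subsection{Basic properties of $R_a$}

Let $a\in C_c^\infty(\R^2)$ be real, and define
\[
Da(x,\om)=\int_0^\infty a(x+t\om^\perp)\,dt,\qquad
R_af(\om,s)=\int_{L(\om,s)}e^{-Da(x,\om)}f(x)\,dx .
\]
This is the generalized Radon transform that models SPECT. Put
\[
h=\tfrac12(I+iH)Ra,\qquad \kappa(x,\om)=h(\om,x\cdot\om)-Da(x,\om).
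\]
We use two facts from Natterer's proof \cite{Na01} of Novikov's inversion formula \cite{No}.
\begin{enumerate}[(N1)]
\item The Fourier series of the smooth function $\om\mapsto\kappa(x,\om)$ contains only positive odd powers of $\om$.
\item For real $f\in C_c^\infty(\R^2)$ and $G=e^hR_af$,
\[
f(x)=\frac1{4\pi}\Re\dv\int_{S^1}\om\,e^{-\kappa(x,\om)}(HG)(\om,x\cdot\om)\,d\om .
\]
\end{enumerate}
In (N2), the factor $\om$ is read as a real vector in $\R^2$.

\subsection{The uniqueness theorem}

\begin{theorem}\label{thm:att}
Let $U\subset\Xi$ be open and symmetric, and let $a\in C_c^\infty(\R^2)$ be real. If $f\in L^1(\R^2)$ has compact support and $\supp R_af\subset U$, then $\supp f\subset\Sh(U)$.

More precisely, let $E$ be compact and symmetric with $\supp R_af\subset E$ and $E_\eps\subset U$. Then $f=0$ on $B(x_0,\eps/24)$ for every $x_0\notin\Sh(U)$.
\end{theorem}

So every point that is determined without attenuation remains determined with any known smooth attenuation. No smallness or analyticity of $a$ is required. The form of the weight is essential, since Boman \cite{Bo} constructed a smooth positive weight that has a ghost even for complete data.

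\section{Two limited data problems}\label{sec:appl}

\subsection{The interior problem}

Let the field of view $F$ be a nonempty compact convex set, and let $D\supset F$ be an open convex set that contains the support of the object. The missing set $U(F,D)$ consists of the lines that meet $D$ and do not meet $F$. We call a closed, nondegenerate elliptic disc \emph{admissible} if it is contained in $D$ and contains $F$ in its interior.

\begin{theorem}\label{thm:interior}
The set $\Sh(U(F,D))$ is the union of the admissible ellipses. If $F$ and $D$ are symmetric about the origin, it is the union of the admissible ellipses centered at the origin.
\end{theorem}

H\"agg's theorem decides when this set is empty. Theorem \ref{thm:interior} shows that a part of the object can be determined even when it is not empty.

\begin{example}
Let $D=(-1,1)^2$ and $F=[-\rho,\rho]^2$ with $\rho<1/\sqrt2$. Then the point $(t,t)$ is undetermined if and only if $t^2+\rho^2<1$. Indeed, suppose that an admissible centered ellipse with support function $(\om^{\mathsf T}Q\om)^{1/2}$ contains $(t,t)$. Testing in the two diagonal directions gives
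\[
4t^2+4\rho^2<2(Q_{11}+Q_{22})<4 .
\]
Conversely, if $t^2+\rho^2<1$, take the ellipse with axes along the diagonals and with semi-axes slightly larger than $\sqrt2\max(|t|,\rho)$ and $\sqrt2\rho$. Thus the corners of the object are determined, while no point of the field of view is.
\end{example}

\subsection{Data with metal traces removed}

Lines that pass through metal are commonly discarded. Let $y_1,\dots,y_N$ be distinct points, and let $U^\eps$ be the set of lines that meet at least one of the discs $B(y_j,\eps)$. Let
\[
\Gamma=\bigcup_{i,j}[y_i,y_j]
\]
be the union of the points and the segments joining them.

\begin{theorem}\label{thm:metal}
For every $\eps>0$ we have $\Gamma+B(0,\eps)\subset\Sh(U^\eps)$. For every $\rho>0$ we have $\Sh(U^\eps)\subset\Gamma+B(0,\rho)$ when $\eps$ is sufficiently small.
\end{theorem}

Streaks between metal objects are familiar as artifacts of filtered backprojection \cite{PCS}. The first inclusion shows that no method can recover $f$ along these segments from the remaining lines alone. The second shows that, for small objects, there is no other obstruction to uniqueness. For three objects at the vertices of a triangle, the support theorem gives only the exterior of the triangle. Theorem \ref{thm:metal} gives its interior as well, apart from thin strips along the sides. By Theorem \ref{thm:att}, the same points are determined in SPECT.

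\begin{example}
The smallness of $\eps$ matters. Let $y_1,y_2,y_3$ be the cube roots of unity. Then $\max_jy_j\cdot\om\in[\frac12,1]$, so for $\eps>\frac14$ every tangent to the circle $|x|=\frac34$ is missing. As in the proof of Theorem \ref{thm:interior}, the whole disc $|x|<\frac34$ is then undetermined. For $\frac14<\eps<\frac12$, its center lies outside $\Gamma+B(0,\eps)$.
\end{example}

\section{Concluding remarks}

We have identified the region of uniqueness of the planar Radon transform for an arbitrary open set of missing lines, and we have shown that attenuation does not reduce this region. Some questions remain. If the missing set $E$ is closed, Theorem \ref{thm:main} places the undetermined set between $\Sh(\operatorname{int}E)$ and the intersection of the sets $\Sh(U)$ over open $U\supset E$. We have not decided the points in between. For $a\ne0$ we prove only the uniqueness statement, and we do not claim that attenuated ghosts fill $\Sh(U)$. We give no stability estimate. Finally, the Hardy space model uses that the directions form a circle, so our proof does not cover hyperplanes in higher dimensions.

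\appendix
\section{Appendix}

\subsection*{The Hardy space model}

We first recall the construction of \cite[Lemma 7]{Ha} in the form that we need. Let $m$ be a finite positive measure with compact support in $\Lambda$. Let $\Hc$ be the closure of $\mathcal P$ in $L^2(m)$, and let $\K=\Hc\ominus z\Hc$. Denote by $V$ and $S$ the operators of multiplication by $z$ and $w$ on $\Hc$. They commute, and $V$ is an isometry. Since $\bar w=\bar zw$ on $\Lambda$, we have $S^*=V^*S$.

The space $\K=\ker V^*$ is invariant under $S^*$. Let $T$ be the compression of $S$ to $\K$, so that $T^*=S^*|_\K$. For $e\in\K$,
\begin{equation}\label{eq:we}
we=(I-VV^*)Se+VV^*Se=Te+zT^*e .
\end{equation}
The spaces $z^n\K\subset L^2(m)$, $n\in\mathbb Z$, are mutually orthogonal. So $\sum z^ne_n\mapsto\sum z^ne_n$ defines an isometry $J:L^2(S^1;\K)\to L^2(m)$, where $S^1$ carries normalized arc length. By \eqref{eq:we}, $J$ intertwines multiplication by $z$, $\bar z$ and $\ell_T(z)$ with multiplication by $z$, $\bar z$ and $w$. Also $\ell_T(z)^*=\bar z\ell_T(z)$ for $|z|=1$. The Stone--Weierstrass theorem therefore gives
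\begin{equation}\label{eq:inter}
J\,\phi(z,\ell_T(z))=\phi\,J\qquad\text{for all }\phi\in C(\Lambda).
\end{equation}
If $\phi$ vanishes on $\supp m$, then the norm continuous function $\phi(z,\ell_T(z))$ vanishes identically. Hence $\iota(\Sigma(T))\subset\supp m$. If $J$ is onto, the same argument gives the reverse inclusion.

\begin{proof}[Proof of Proposition \ref{prop:hull}]
Suppose that $\Sigma(T)\subset E$ and $w_0\in\spec\ell_T(z_0)$, and let $p\in\mathcal P$. For $|z|=1$ the operator $\ell_T(z)$ is normal, so $\|p(z,\ell_T(z))\|\le\max_{\iota(E)}|p|$. By the maximum principle, this bound holds at $z_0$. Since $p(z_0,w_0)\in\spec p(z_0,\ell_T(z_0))$, the point $(z_0,w_0)$ is in the hull.

Conversely, let $m$ be a probability measure on $\iota(E)$ that represents $(z_0,w_0)$, and form the model. The functional $\lambda(p)=\int p\,dm$ on $\Hc$ satisfies $\lambda(zp)=z_0\lambda(p)$ and $\lambda(wp)=w_0\lambda(p)$. The function $1-\bar z_0z$ is orthogonal to $z\Hc$, and $\lambda(1-\bar z_0z)=1-|z_0|^2$. So $\lambda$ does not vanish on $\K$. Applying $\lambda$ to \eqref{eq:we} gives
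\[
\lambda\big((\ell_T(z_0)-w_0)e\big)=0\qquad\text{for all }e\in\K .
\]
Thus $\ell_T(z_0)-w_0$ is not onto, and $\Sigma(T)\subset E$ by the construction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Form the model for $m=|\nu|$, and write $d\nu=\gamma\,dm$ with $|\gamma|=1$. The Wold decomposition is
\[
\Hc=J\big(H^2(\K)\big)\oplus\Hc_\infty,\qquad\Hc_\infty=\bigcap_{n\ge0}z^n\Hc .
\]
The space $\Hc_\infty$ is invariant under multiplication by $z$, $\bar z$, $w$ and $\bar w=\bar zw$, hence by all continuous functions. It lies in $z\Hc$, which $\nu$ annihilates. So for $g\in\Hc_\infty$ the measure $g\nu$ annihilates all continuous functions, and $g=0$. Thus $\Hc=J(H^2(\K))$. The range of $J$ now contains $1$, so $J$ is onto by \eqref{eq:inter}. Hence $\iota(\Sigma(T))=\supp\nu$.

Put $u=J^{-1}1\in H^2(\K)$ and $v=J^{-1}\bar\gamma$. The hypothesis on $\nu$ says that $v\perp zH^2(\K)$. By \eqref{eq:inter},
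\[
\int\phi\,d\nu=\ip{\phi(z,\ell_T(z))u}{v}_{L^2(S^1;\K)},\qquad\phi\in C(\supp\nu).
\]
Let $q$ be as in the statement. Invertibility for $|z|=1$ means that $q$ has no zeros on $\iota(\Sigma(T))$. Invertibility for $|z|\le1$ gives $z\psi(z)\,q(z,\ell_T(z))^{-1}u\in zH^2(\K)$. This function is orthogonal to $v$, so the integral vanishes.
\end{proof}

\subsection*{The two localization results}

\begin{proof}[Proof of Proposition \ref{prop:weyl}]
Write $\W=\W_T$. We assume that $\W=0$ on a disc $O$, and we show that $\ell_{T-x}(z)$ is invertible for $x\in O$ and $|z|<1$.

With $\xi\cdot A=\xi_1A_1+\xi_2A_2$, we have $i\,\xi\cdot\nabla_\xi\,e^{-i\xi\cdot A}=(\xi\cdot A)e^{-i\xi\cdot A}$. This says that the compactly supported field $Y_j=(x_j-A_j)\W$ satisfies $\partial_1Y_1+\partial_2Y_2=0$. Let $\Phi$ be the Newtonian potential of $\partial_2Y_1-\partial_1Y_2$. Then
\[
Y_1=\partial_2\Phi,\qquad Y_2=-\partial_1\Phi .
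\]
The distribution $\Phi$ is constant outside a large disc and tends to zero at infinity, so it has compact support. On $O$ it equals a constant operator $\Phi_0$.

Fix $|z|<1$ and put $B(x)=\ell_x(z)-\ell_T(z)$. With $\partial=\frac12(\partial_1-i\partial_2)$, we get
\[
B\,\W=(Y_1+iY_2)+z(Y_1-iY_2)=-2i(\bar\partial-z\partial)\Phi .
\]
The function $e(x)=1/\ell_x(z)$ is locally integrable. The change of variable $w=\ell_x(z)$ shows that $(\bar\partial-z\partial)e=\pi\delta_0$. Let $C=\W*e$. Since $\ell_x(z)$ is real linear in $x$ and $\W*1=I$,
\begin{equation}\label{eq:left}
BC=\W*1+(B\,\W)*e=I-2\pi i\,\Phi .
\end{equation}
The distribution $\W$ is self-adjoint on real test functions. Taking adjoints gives $\W(x_1-A_1)=\partial_2\Phi^*$ and $\W(x_2-A_2)=-\partial_1\Phi^*$. The same computation therefore yields
\begin{equation}\label{eq:right}
CB=I-2\pi i\,\Phi^* .
\end{equation}

On $O$, the distribution $C$ is a smooth function with values in the bounded operators. Computing $BCB$ from \eqref{eq:left} and from \eqref{eq:right}, we find $\Phi_0B(x)=B(x)\Phi_0^*$ for all $x\in O$. The values of $B$ at two distinct points differ by a nonzero scalar, so $\Phi_0=\Phi_0^*$. Hence $BC=CB=I-2\pi i\Phi_0$ is invertible on $O$, and so is $B=-\ell_{T-x}(z)$.
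\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:detour}]
Put $\eta=\eps/3$ and
\[
M_\om=\Re\big(\bar\om(T-x_0)\big),\qquad M'_\om=\Im\big(\bar\om(T-x_0)\big).
\]
By \eqref{eq:perturb} and \eqref{eq:shadow},
\begin{equation}\label{eq:robust}
\ell_{T+K-x_0}(z)\ \text{ is invertible for }|z|<1\text{ and }\|K\|\le\eps .
\end{equation}
Take $K=\om(K_1+iK_2)$ with $K_1,K_2$ self-adjoint and $\|K_1\|+\|K_2\|\le\eps$. Then \eqref{eq:polar} shows that
\begin{equation}\label{eq:robust2}
M_\om+K_1+i\tau(M'_\om+K_2)\ \text{ is invertible for }0<\tau\le1 .
\end{equation}

\emph{Step 1: a sign for each direction.} Let $\mathcal V_\om$ be the set of unit vectors $v$ with $\|M_\om v\|<\eta$. We claim that
\begin{equation}\label{eq:definite}
|\ip{M'_\om v}{v}|>\eta\qquad\text{for }v\in\mathcal V_\om .
\end{equation}
Suppose that this fails for some $v$. Put $K_2=-\ip{M'_\om v}{v}I$ and $\xi=M_\om v+i\tau(M'_\om+K_2)v$, with $\tau>0$ so small that $\|\xi\|<\eta$. The number $\alpha=\ip{\xi}{v}$ is real. Write $\xi=\alpha v+\xi'$ and define
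\[
K_1u=-\alpha\ip{u}{v}v-\ip{u}{v}\xi'-\ip{u}{\xi'}v .
\]
Then $K_1$ is self-adjoint, $K_1v=-\xi$, and $\|K_1\|\le|\alpha|+\|\xi'\|\le2\eta$. So $\|K_1\|+\|K_2\|\le\eps$, and the operator in \eqref{eq:robust2} annihilates $v$. This contradiction proves \eqref{eq:definite}.

The set $\mathcal V_\om$ is connected or empty. To see this, write $v\in\mathcal V_\om$ as $v_1+v_2$, where $v_1$ is its component in the spectral subspace of $M_\om$ for $(-\eta,\eta)$. The normalized vectors $v_1+tv_2$, $0\le t\le1$, stay in $\mathcal V_\om$. The unit sphere of that complex subspace is connected and lies in $\mathcal V_\om$.

Hence $\ip{M'_\om v}{v}$ has a single sign on $\mathcal V_\om$. Let $\Theta_\pm$ be the set of $\om$ for which $\mathcal V_\om$ is nonempty and this sign is $\pm$. These two sets are open and disjoint, and $\Theta_-=-\Theta_+$. They cover the compact set
\[
\Theta=\{\om:\operatorname{dist}(0,\spec M_\om)\le\eta/2\}=-\Theta .
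\]

\emph{Step 2: choice of $k$.} The sets $\Theta\cap\Theta_\pm$ are compact, disjoint and antipodal. So there is a real trigonometric polynomial $b\not\equiv0$ with $b(-\om)=-b(\om)$ and $\pm b>0$ on $\Theta\cap\Theta_\pm$. Write $b=\Im\beta$, where $\beta$ is an odd polynomial in $\om$, and define $k$ by $k(\om^2)=2\om\beta(\om)$. Then (i) holds.

\emph{Step 3: invertibility near the circle.} Let $d=x-x_0$ with $|d|\le\eta/8=\eps/24$, and let $z=r\om^2$. Put $\beta_r(\om)=\bar\om k(z)/(1+r)$. By \eqref{eq:polar}, the operator in (ii) is a nonzero multiple of
\[
B=M_\om-d\cdot\om+i\tau\,(M'_\om-d\cdot\om^\perp)+\delta\beta_r(\om).
\]
Since $\beta_r\to\beta$ uniformly as $r\to1$, we can choose $r_1<1$ and $\delta_0>0$ such that, for $r_1\le r\le1$,
\[
\tau(\|T-x_0\|+\eta)\le\eta/8,\qquad\delta_0|\beta_r|\le\eta/8,\qquad\pm\Im\beta_r>0\ \text{ on }\Theta\cap\Theta_\pm .
\]
Let $r\ge r_1$, and let $v$ be a unit vector with $\|Bv\|\le\eta/8$ or $\|B^*v\|\le\eta/8$. Then $\|M_\om v\|\le\eta/2$, so $\om\in\Theta$ and $v\in\mathcal V_\om$. By \eqref{eq:definite}, the numbers $\ip{M'_\om v}{v}-d\cdot\om^\perp$ and $\Im\beta_r(\om)$ have the same sign. Therefore
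\[
|\Im\ip{Bv}{v}|\ge\delta\,|\Im\beta_r(\om)|>0 .
\]
This lower bound does not depend on $v$. Thus both $B$ and $B^*$ are bounded below, and $B$ is invertible.

\emph{Step 4: invertibility inside.} By \eqref{eq:robust} with $K=-d$, the operator $\ell_{T-x}(z)$ is invertible on the compact set $|z|\le r_1$, $|d|\le\eta/8$. After decreasing $\delta_0$, it stays invertible there when $\delta k(z)$ is added.
\end{proof}

\subsection*{The main theorems}

\begin{proof}[Proof of Theorem \ref{thm:att}]
The first statement follows from the second. The weight is real, so we may assume that $f$ is real. Put $G=e^hR_af$ and $d\nu=G\,ds\,d\om$.

\emph{The inversion formula in weak form.} Let $\varphi\in C_c^\infty(B(x_0,\eps/24))$ be real, and define
\[
\chi(\om,s)=\int_{L(\om,s)}e^{-\kappa(x,\om)}\,\om\cdot\nabla\varphi(x)\,dx\ \in C_c^\infty(\Xi).
\]
Integrating (N2) against $\varphi$ gives
\begin{equation}\label{eq:weak}
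\int f\varphi\,dx=\frac1{4\pi}\Re\int H\chi\,d\nu .
\end{equation}
By density, this holds for all real $f\in L^1$ with compact support. On $L(\om,s)$ we have $e^{h-\kappa}=e^{Da}$. Hence
\begin{equation}\label{eq:real}
G\chi\ \text{ is real.}
\end{equation}
We must show that the right-hand side of \eqref{eq:weak} is zero, and we may assume $\nu\ne0$.

\emph{The pencil.} By (N1), for integers $j>n\ge0$,
\[
\int\om^js^n\,d\nu=\int f(x)\int_{S^1}e^{\kappa(x,\om)}\,\om^j(x\cdot\om)^n\,d\om\,dx=0,
\]
because the inner integrand contains only positive powers of $\om$. So the measures $\nu_0=\iota_*\nu$ and $\nu_1=\iota_*(\bar\om\nu)$ both annihilate $z\mathcal P$. Every continuous function on $\Xi$ has the form $\phi_0\circ\iota+\bar\om\,\phi_1\circ\iota$, and therefore
\[
\supp\nu_0\cup\supp\nu_1=\iota(\supp\nu)\subset\iota(E).
\]
Apply Proposition \ref{prop:model} to those of $\nu_0,\nu_1$ that are nonzero, and let $T$ be the direct sum of the resulting operators. Then $\Sigma(T)\subset E$. Let $k$, $\beta$ and $\delta_0$ be given by Proposition \ref{prop:detour}. For $x\in\supp\varphi$ and $0<\delta\le\delta_0$, put
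\[
q(z,w)=w-\ell_x(z)+\delta k(z),\qquad\text{so that}\qquad q\circ\iota=2\om\,\big(s-x\cdot\om+\delta\beta(\om)\big).
\]
The operator $q(z,\ell_T(z))$ is invertible for $|z|\le1$. In particular, $q\circ\iota$ has no zeros on $\supp\nu$.

Let $\psi$ be a smooth function on $S^1$ that contains only positive powers of $\om$. Its even and odd parts give $\psi=z\psi_0(z)+\bar\om z\psi_1(z)$, where $z=\om^2$ and $\psi_0,\psi_1$ are holomorphic in the disc and continuous on its closure. Proposition \ref{prop:model}, applied to $q$ and $q^2$, yields
\begin{equation}\label{eq:zero}
\int\frac{\psi(\om)}{(q\circ\iota)^j}\,d\nu=0,\qquad j=1,2 .
\end{equation}

\emph{Moving the contour.} For the directions with $\Im\beta(\om)\ne0$, define
\[
\chi_\delta(\om,s)=\frac1\pi\int_\R\frac{\chi(\om,t)\,dt}{s+\delta\beta(\om)-t}
=\frac1\pi\int_{\R^2}\frac{e^{-\kappa}\,\om\cdot\nabla\varphi}{s-x\cdot\om+\delta\beta(\om)}\,dx .
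\]
An integration by parts in $x$ gives
\[
\chi_\delta=\frac1\pi\int_{\R^2}\varphi(x)\,e^{-\kappa}
\left(\frac{2\om\,(\om\cdot\nabla_x\kappa)}{q\circ\iota}-\frac{4\om^2}{(q\circ\iota)^2}\right)dx .
\]
Here $\om\cdot\nabla_x=\om\partial+\bar\om\bar\partial$. By (N1), the functions $\om(\om\cdot\nabla_x\kappa)e^{-\kappa}$ and $\om^2e^{-\kappa}$ contain only positive powers of $\om$. For fixed $\delta$, the function $q\circ\iota$ is bounded away from zero for $x\in\supp\varphi$ and $(\om,s)\in\supp\nu$. So Fubini's theorem and \eqref{eq:zero} give $\int\chi_\delta\,d\nu=0$.

Now let $\delta\to0$. The functions $\chi_\delta$ are Cauchy integrals of the smooth function $\chi$, so they are uniformly bounded. By Plemelj's formula they converge to $H\chi-i\sgn(\Im\beta)\chi$ for all but finitely many $\om$. Dominated convergence gives
\[
\int H\chi\,d\nu=i\int\sgn(\Im\beta)\,G\chi\,ds\,d\om .
\]
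By \eqref{eq:real}, this number is purely imaginary. Hence $\int f\varphi\,dx=0$ by \eqref{eq:weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Let $f_j=f*\varphi_j$, where $\varphi_j$ is an approximate identity with shrinking supports. There are a compact symmetric set $E$ and $\eps>0$ such that $\supp Rf_j\subset E$ for large $j$ and $E_\eps\subset U$. Let $x_0\notin\Sh(U)$. By Theorem \ref{thm:att} with $a=0$, these $f_j$ vanish on $B(x_0,\eps/24)$, and so does $f$.

(b) Let $x\in\Sh(U)$. Choose $T$ as in \eqref{eq:shadow} and $\eps>0$ with $\Sigma(T)_\eps\subset U$. By Proposition \ref{prop:weyl}, there are vectors $u,v$ and a test function $\varphi\in C_c^\infty(B(x,\eps))$ with $\ip{\W_T(\varphi)u}{v}\ne0$. Let $f$ be the convolution of $\ip{\W_Tu}{v}$ with $y\mapsto\varphi(x-y)$. Then $f\in C_c^\infty(\R^2)$, $f(x)\ne0$, and $\supp Rf\subset\Sigma(T)_\eps$. The real or the imaginary part of $f$ has the required properties.
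\end{proof}

\subsection*{The applications}

\begin{proof}[Proof of Theorem \ref{thm:interior}]
Write $U=U(F,D)$. We first show that an admissible ellipse lies in $\Sh(U)$. It can be enlarged slightly, so it is enough to treat its interior. By Theorem \ref{thm:main}, the shadow is covariant under affine maps, and we may assume that the ellipse is the unit disc. For
\[
T=\begin{pmatrix}0&2\\0&0\end{pmatrix}
\]
the set $\Sigma(T)\subset U$ consists of the tangents to the unit circle, and $\spec\ell_T(z)=\{w:w^2=4z\}$. Given $x=\rho e^{i\alpha}$ with $0\le\rho<1$, choose $t\in[0,1)$ with $\rho(1+t^2)=2t$, and let $z=t^2e^{2i\alpha}$. Then $\ell_x(z)^2=4z$, so $x\in\Sh(U)$.

Conversely, let $x\in\Sh(U)$. Then $x$ is in the closed numerical range of some $T$ with $\Sigma(T)\subset U$. After adding a small scalar to $T$, we have $x=\ip{Tv}{v}$ with $\|v\|=1$.

If $F$ and $D$ are symmetric about the origin, then $h_F(\om)<\|A_\om v\|<h_D(\om)$ and $x\cdot\om\le\|A_\om v\|$. Since $\|A_\om v\|^2$ is a positive definite quadratic form in $\om$, the function $\|A_\om v\|$ is the support function of an admissible centered ellipse that contains $x$.

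In general we follow the construction in \cite[Theorem 10]{Ha}, adapted to the vector $v$. Translate so that $0\in F$. Then every $A_\om$ is invertible. By \cite[Lemma 8]{Ha}, a pencil with this property has a closed subspace $\mathcal M\ne0$ such that $A_\om\mathcal M=\mathcal M^\perp$ for all $\om$. On $\mathcal M\oplus\mathcal M^\perp$ we therefore have
\[
A_\om=\begin{pmatrix}0&Y_\om\\Y_\om^*&P_\om\end{pmatrix}.
\]
The operator $Y_\om^*$ is onto, so $Y_\om$ is bounded below. Write $v=v_0+cn$, with $v_0\in\mathcal M$, $c\in\C$ and a unit vector $n\in\mathcal M^\perp$. Let $\lambda(\om)$ be the positive root of
\[
Q_\om(s)=s^2-s\ip{P_\om n}{n}-\|Y_\om n\|^2 .
\]
It is the sum of a linear form in $\om$ and the square root of a positive definite quadratic form. So $\lambda$ is the support function of an ellipse.

For $s>0$, the Schur complement of $s-A_\om$ is $Z(s)=s-P_\om-s^{-1}Y_\om^*Y_\om$, and $Q_\om(s)=s\ip{Z(s)n}{n}$. The operator $Z(s)$ is negative definite for small $s$. It is invertible for $0<s\le h_F(\om)$, because the corresponding lines meet $F$. So it is negative definite on this interval, and $\lambda(\om)>h_F(\om)$. At $s=\max\spec A_\om$, which is positive, we have $Z(s)\ge0$. So $\lambda(\om)\le\max\spec A_\om<h_D(\om)$. Thus the ellipse is admissible. Finally,
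\begin{align*}
\lambda(\om)-x\cdot\om
&=\lambda\|v_0\|^2-2\Re\ip{cY_\om n}{v_0}+|c|^2\big(\lambda-\ip{P_\om n}{n}\big)\\
&\ge|c|^2\,Q_\om(\lambda)/\lambda=0
\end{align*}
for every $\om$, so the ellipse contains $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metal}]
Let $\mu$ be the uniform probability measure on $[y_i,y_j]$, and let $f$ be a derivative of $\mu$ transversal to the segment. If $i=j$, take $f=\delta_{y_i}$. Then $\supp f=[y_i,y_j]$. For each $\om$, the measure $R\mu(\om,\cdot)$ is uniform on the interval between $y_i\cdot\om$ and $y_j\cdot\om$. So $Rf$ is supported on the lines through $y_i$ or $y_j$. Every translate of $f$ by less than $\eps$ is thus a ghost for $U^\eps$, and Theorem \ref{thm:main}(a) gives the first inclusion.

The sets $\Sh(U^\eps)$, $\eps\le1$, are uniformly bounded. For the second inclusion it is therefore enough to show that $x\in\Gamma$ whenever $x_n\in\Sh(U^{\eps_n})$, $\eps_n\to0$ and $x_n\to x$. Choose $T_n$ for $x_n$ as in \eqref{eq:shadow}. These operators are uniformly bounded. If an operator is not invertible, then it or its adjoint fails to be bounded below. So \eqref{eq:polar} gives $\om_n\in S^1$, numbers $\tau_n$ with $0<|\tau_n|\le1$, and unit vectors $v_n$ such that
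\[
\big\|\big[\Re\big(\bar\om_n(T_n-x_n)\big)+i\tau_n\Im\big(\bar\om_n(T_n-x_n)\big)\big]v_n\big\|\le|\tau_n|/n .
\]
Taking the real and imaginary parts of the inner product with $v_n$, we find that $\ip{T_nv_n}{v_n}\to x$.

Now pass to the ultraproduct of the Hilbert spaces along a free ultrafilter. We obtain an operator $T$, a unit vector $v$, a direction $\om_0$ and $\tau\in[-1,1]$ with
\begin{equation}\label{eq:limit}
\ip{Tv}{v}=x,\qquad
\big[\Re\big(\bar\om_0(T-x)\big)+i\tau\Im\big(\bar\om_0(T-x)\big)\big]v=0 .
\end{equation}
Since $\Sigma(T_n)\subset U^{\eps_n}$, the pencil of $T$ satisfies $\prod_j(A_\om-y_j\cdot\om)=0$ for every $\om$.

This forces $T$ to be normal, as in the theorem of Motzkin and Taussky \cite{MT}. Indeed, put $A(t)=\Re T+t\Im T$ and $\lambda_j(t)=\Re y_j+t\Im y_j$. For all but finitely many real $t$,
\[
\Pi_j(t)=\prod_{i\ne j}\frac{A(t)-\lambda_i(t)}{\lambda_j(t)-\lambda_i(t)}
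\]
is the orthogonal projection onto the kernel of $A(t)-\lambda_j(t)$. It is a rational function of $t$ whose poles can lie only on the real axis or at infinity, and it is bounded on the real axis. So it is constant, and $T=\sum y_j\Pi_j$.

By the second equation in \eqref{eq:limit}, $\Pi_jv\ne0$ only if $(y_j-x)\cdot\om_0=0$. By the first, $x=\sum\|\Pi_jv\|^2y_j$. Thus $x$ is a convex combination of points $y_j$ that lie on one line, and $x\in\Gamma$.
\end{proof}

\end{document}
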